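# Untangling Trivial Knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every diagram of the unknot with $n$ crossings can be reduced to a circle by $O(n^5\log^5 n)$ Reidemeister moves, through diagrams with $O(n^2)$ crossings. The best published upper bound is Lackenby's $(236n)^{11}$. Our proof reduces untangling a knot to tightening an exponentially large family of planar curves drawn on a spanning disk. We show that a least-weight normal disk is shallow, using Brouwer's theory of plane homeomorphisms. We then show that the curves on a shallow disk can be tightened in few parallel rounds, and that almost all of a round can be carried out with nearly cubically many Reidemeister moves.

## 1 Introduction

A knot diagram is a generic closed curve in the plane with an upper strand chosen at each crossing. A diagram represents the unknot exactly when it can be turned into a circle by the following *Reidemeister moves*:

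- **I:** Delete or create an empty loop.
- **II:** Delete or create an empty bigon in which one strand lies above the other.
- **III:** Slide a strand above or below a crossing.

We show that $O(n^5\log^5 n)$ moves always suffice for a diagram with $n$ crossings.

### 1.1 Past Results

If we forget which strand is on top, Reidemeister moves become *homotopy moves* on a planar curve. Chang and Erickson [3] proved that the worst-case number of homotopy moves needed to simplify a curve is $\Theta(n^{3/2})$. Aranguri, Chang, and Fridman [1] achieved the same bound without creating crossings.

Much less is known for knots. Hass and Nowik [12] constructed unknot diagrams that need $\Omega(n^2)$ moves. Hass and Lagarias [10] proved an upper bound of $2^{O(n)}$ by sliding the knot across a normal spanning disk. Every piecewise-linear spanning disk can be exponentially large [13], so this method cannot do better.

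Building on work of Birman and Menasco [2] and Cromwell [4], Dynnikov [5] proved that grid diagrams of the unknot can be simplified without enlarging the grid. Lackenby [15] combined Dynnikov's moves with normal surface theory to prove the bound $(236n)^{11}$. His argument performs $O(n^8)$ large moves one after another, each costing $O(n^3)$ Reidemeister moves. He recently obtained a polynomial bound for each fixed link type [16].

### 1.2 New Results

**Theorem 1.1.** *Every diagram of the unknot with $n\ge2$ crossings can be transformed into a circle by $O(n^5\log^5 n)$ Reidemeister moves. Every intermediate diagram has $O(n^2)$ crossings.*

Like Lackenby, we measure progress by the number of times a spanning disk meets the binding of an open book. The main difference is that we simplify the disk in many places at once.

In Section 2, we study planar curves. We show that a quadrangulated disk with a shallow spanning tree can be tightened in few parallel rounds of bigon removals.

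In Section 3, we use the rectangular surfaces of Dynnikov and Prasolov [6, 7] to turn bigon removals into Reidemeister moves. One removal can cost $O(n^3)$ moves. We show that all but a polynomially small fraction of a round costs only $O(n^3\log^2 n)$, even if the round has exponentially many bigons.

In Section 4, we prove that a least-weight spanning disk is shallow: every point is within distance $O(n\log^2 n)$ of a small connected set. Lackenby used first-return maps to rule out large Euclidean regions in such a disk. Our argument needs no assumption on the local geometry.

Section 5 combines these results.

### 1.3 Definitions

View $S^3$ as an open book. Its *binding* is a circle, and its *pages* are disks indexed by a circle of *times*. An *arc presentation* of size $N$ is a knot that meets the binding in $N$ points, called *columns*, and consists of $N$ arcs in distinct pages, called *rows*. Each end of a row determines a *corner* in the torus $\mathbb T=\text{binding}\times\text{time}$. Cutting $\mathbb T$ into a square and joining corners by horizontal and vertical segments, with vertical segments on top, gives a *grid diagram*.

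An *exchange* swaps two adjacent columns whose corners do not interleave, or two such rows. We use the following facts [15, Lemmas 2.1–2.3].

- A diagram with $c$ crossings is isotopic to a grid diagram of size $O(c)$.
- An exchange costs at most $N$ Reidemeister moves.
- Moving a cut of $\mathbb T$ past one row or column costs at most $N^2$ moves.

So all grid diagrams of one presentation are within $O(N^3)$ moves of each other. We assume throughout that $N$ is large.

## 2 Parallel Tightening

A *two-colored tangle* is a set of simple boundary-to-boundary arcs in a disk, each red or blue, in which only arcs of different colors cross. It is *tight* if no two arcs cross twice. A *round* removes any set of empty bigons whose crossings are all distinct.

### 2.1 Zipping

**Lemma 2.1.** *Take a tight two-colored tangle with $p$ endpoints, and mark a boundary point, called the tip. Repeatedly join the two endpoints next to the tip by a cap, each time joining two different arcs of the same color. The resulting tangle can be tightened in $O(p)$ rounds.*

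**Proof.** First we tighten sequentially, after each cap. Suppose the cap joins red arcs $a$ and $a'$. A blue arc that crosses both cuts off a region between them. By tightness, no red arc enters this region, and any blue arc that enters it crosses both $a$ and $a'$. So the blue arcs crossing both form the rungs $1,\dots,\ell$ of an empty ladder that starts at the cap. Removing one bigon per rung, in order, makes the tangle tight again.

Now schedule the removal at rung $r$ of the $i$th cap for time $10i+r$. For an edge $e$ of a tight tangle, let $d(e)$ be the number of other arcs that separate $e$ from the tip. We claim that after cap $i$, every crossing deleted from $e$ has time at most $10i+d(e)+1$.

A cap changes $d$ by at most $2$ on the edges it leaves alone. The edges incident to the two crossings of rung $r$ have $d\le r$, so the crossings previously deleted from them have times less than $10i+r$. The new blue edge at rung $r$ has $d\ge r-1$, and the new red edge has $d\ge\ell$. The claim follows by induction.

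Hence, when a removal is due, all crossings between its two crossings, along either arc, are already gone. These two crossings then bound a bigon that no arc enters. The last removal occurs at time $O(p)$. ∎

### 2.2 Quadrangulations

Consider a disk divided into quadrilateral *tiles*. Its *dual curves* cross each tile between opposite sides. Suppose they form a two-colored tangle. An empty bigon is then an interior vertex of degree $2$. Removing it deletes that vertex and its two tiles, and identifies the two vertices opposite to it.

Let $F$ be a spanning tree that contains all boundary edges but one. The remaining interior edges are dual to a tree $F^*$ on the tiles. A *piece* is a subtree of $F^*$ with $O(1)$ outgoing edges.

We use a standard recursive bisection of $F^*$ (compare [9, 17]). Alternately delete an edge that balances the number of tiles and an edge that balances the number of outgoing edges. Every subtree produced is a piece, and sizes decrease geometrically. Stopping at size at most $A$ partitions $t$ tiles into $O(1+t/A)$ pieces.

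**Lemma 2.2.** *Let $S$ be a piece. Suppose every path in $F$ that uses only sides of tiles in $S$ has length at most $\lambda$. Then $O(\lambda\log|S|)$ rounds, using only tiles of $S$, reduce $S$ to $O(\lambda^2)$ tiles.*

**Proof.** For a piece $S'\subseteq S$, glue its tiles along the edges of $F^*$, and then zip up every backtrack in the boundary walk. The result is a disk $P(S')$. Its boundary consists of $O(1)$ edges outside $F$ and $O(1)$ paths in $F$, so it has length $O(\lambda)$.

If $S'$ is bisected into $S_1$ and $S_2$, then $P(S')$ is obtained by gluing $P(S_1)$ to $P(S_2)$ along one edge and zipping from each end of that edge. Tighten both halves recursively, in parallel. Gluing along one edge preserves tightness, and Lemma 2.1 handles each zip in $O(\lambda)$ rounds. The recursion has depth $O(\log|S|)$. A tight tangle with $O(\lambda)$ endpoints has $O(\lambda^2)$ crossings. ∎

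## 3 Rectangular Disks

Following Dynnikov and Prasolov [6], a *rectangular disk* is a finite set of rectangles in $\mathbb T$ with three properties.

1. Two rectangles that meet either share only corners or cross like a plus sign.
2. On each horizontal or vertical circle that contains a side, the sides form a single chain. We call these circles *levels*.
3. Taking levels as vertices, corners as edges, and rectangles as tiles gives a quadrangulated disk.

Property 1 says that the rectangles meet each generic horizontal circle in nested or disjoint intervals, and that each rectangle is outermost when it begins and when it ends.

A level whose chain is not closed is a *knot level*. The unshared corners form an arc presentation, the *boundary knot*, whose size we denote by $N$. Color the northeast and southwest corners red and the others blue. Each tile is then the crossing of a red and a blue dual curve.

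### 3.1 Wrinkles

A *wrinkle* is an interior level with only two rectangles [7]. By symmetry, consider a vertical wrinkle $v$. Its rectangles are $[v_1,v]\times T_1$ and $[v,v_2]\times T_2$, where $T_1$ and $T_2$ are complementary time intervals. We have $v_1\ne v_2$, since otherwise the two tiles would form a sphere.

These three levels cut the binding into blocks $X=(v_1,v)$, $Y=(v,v_2)$, and $Z=(v_2,v_1)$. The wrinkle is *blocked* if both $v_1$ and $v_2$ are knot levels.

**Lemma 3.1.** *If $v$ is not blocked, its bigon can be removed, leaving a rectangular disk. The boundary knot changes by swapping the columns in $X$ with those in $Y$, which costs $O(N^3)$ Reidemeister moves.*

**Proof.** Delete the two rectangles, and replace the order $v_1,X,v,Y,v_2$ by $Y,v^*,X$. The new level $v^*$ inherits the sides on $v_2$ during $T_1$ and the sides on $v_1$ during $T_2$.

During $T_1$, the levels in $X$ are joined only to each other, and none of their rectangles begins or ends. So moving $X$ just past $v_2$ preserves Property 1 at these times. The same holds for $Y$ during $T_2$. On each of the two horizontal levels, the chain loses two consecutive sides and reconnects at $v^*$.

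The knot's corners in $X$ have times in $T_2$, and its corners in $Y$ have times in $T_1$. So each column of $X$ can be exchanged with each column of $Y$. Here a knot level $v_1$ counts with $X$, and a knot level $v_2$ counts with $Y$. ∎

We can also *peel* a tile that meets the boundary of the disk in a path of one, two, or three edges. Its rectangle has no knot corner in its interior. So peeling it amounts to $O(N)$ exchanges and at most one insertion or deletion of a short step, and costs $O(N^3)$ moves.

**Lemma 3.2.** *Any rectangular disk can be enlarged by a border of $O(N)$ rectangles so that all its old levels become interior. This costs $O(N^4)$ moves. Moreover, the dual curves of a rectangular disk form a two-colored tangle.*

**Proof.** At each unshared corner, add a tiny square diagonally opposite the old rectangle. Then close the chain on each old knot level with one thin rectangle, or with two if alternation of sides requires it. In the second case, make one of the two tiny. The thin rectangles cross the others like plus signs. Peeling first the thin rectangles and then the squares recovers the old disk.

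For the second claim we must rule out closed dual curves. Add a border, so that no wrinkle of the old disk can become blocked. An innermost closed curve bounds an empty bigon on its inside. Remove such bigons until the curve has only two crossings. The next bigon is then a wrinkle with $v_1=v_2$, which is impossible. ∎

### 3.2 Removing Many Wrinkles

A second drawing of the knot is convenient. Cut the circle of times to order the rows by height. In a *polar diagram*, the columns lie on a circle and the rows are curves inside it. Any two curves cross minimally, with the higher one on top.

Each row lies at its own height, so we can redraw it along any other simple curve in $O(N^2)$ moves. To do so, sweep it to the circle and back, as in [3, Lemma 4.1]. Hence any two polar diagrams of a presentation are within $O(N^3)$ moves.

Polar diagrams, grid diagrams, and transposed grid diagrams are also within $O(N^3)$ moves of each other. Indeed, bunch the columns on a short arc, and realize the knot by straight horizontal chords and vertical segments. The three diagrams are views of this polygon from three directions, and rotating the view causes $O(1)$ moves per triple of edges.

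For a block $X$, let $|X|$ be its number of knot columns, and let $k_X$ be the number of rows with exactly one end in $X$.

**Lemma 3.3.** *In a polar diagram, swapping the blocks of a vertical wrinkle costs $O(k_XN^2+k_Y|X|^2)$ moves.*

**Proof.** Cut off $X$ by a curve that crosses only the $k_X$ rows leaving $X$, once each. The region cut off, the *cap* of $X$, contains $O(|X|^2)$ crossings. Do the same for $Y$.

At least one of $T_1$ and $T_2$ is an interval of heights. If $T_2$ is, then every row leaving $Y$ lies entirely above or below the cap of $X$. Slide that cap along the edge of the cap of $Y$, dragging its rows behind it. This costs $O(k_Y|X|^2)$ moves. Otherwise, slide the cap of $Y$ along the cap of $X$, at cost $O(k_XN^2)$. In either case, redrawing the $k_X$ rows that leave $X$ restores a polar diagram. ∎

**Lemma 3.4.** *Mark any set of wrinkles with pairwise disjoint tiles, none of which touches a knot level. For $0<\varepsilon\le1/2$, all but an $\varepsilon$ fraction of them can be removed using $O(N^3\log N\log(1/\varepsilon))$ Reidemeister moves.*

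**Proof.** We treat the vertical wrinkles in a polar diagram; the horizontal ones are symmetric. A marked wrinkle remains a wrinkle when others are removed. If one of its three blocks has no knot column, removing it is free.

For each $i$, choose every $2^i$th knot column as a *sample*. Suppose the smallest block of a wrinkle has between $2^i$ and $2^{i+1}-1$ columns. It contains between one and three samples, and the samples just before and after it lie in the other two blocks. Group the marked wrinkles by $i$, by which block is smallest, and by the samples in that block. There are $O(N/2^i)$ groups at scale $i$. We claim that one group can be removed in $O(2^iN^2)$ moves.

All wrinkles $v^1,\dots,v^k$ of a group share columns $x\in X$, $y\in Y$, and $z\in Z$. Cut the binding at $z$. At the time of a corner of $y$, all their left rectangles are present and span $x$, so these rectangles are nested. The right rectangles are nested for the same reason. After renumbering,
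$$v_1^k<\dots<v_1^1<x<v^1<\dots<v^k<y<v_2^k<\dots<v_2^1 .$$

Remove the wrinkles in the order $v^1,\dots,v^k$. Write $X_r,Y_r,Z_r$ for the original blocks of $v^r$, and let $X_0=\varnothing$. The $r$th removal swaps $X'_r=X_r\setminus X_{r-1}$ with $Y_r$. The sets $X'_r$ are disjoint. We apply Lemma 3.3 in three cases.

- If $X$ is the smallest block, then $\sum_r|X'_r|<2^{i+1}$, and the claim follows.
- If $Y$ is the smallest block, use the mirror-image argument.
- If $Z$ is the smallest block, let $Z^*=Z_1\cup Z_k$. No row joins any $X_r$ to $Y_r$. So every row leaving $X'_r$ or $Y_r$ has an end in $Z^*$. Thus $\sum_rk_{X'_r}$ and each $k_{Y_r}$ are $O(2^i)$, while $\sum_r|X'_r|^2\le N^2$.

This proves the claim.

The cost bounds of all groups sum to some $B=O(N^3\log N)$. So there is a group whose cost bound $b$ buys at least a $b/B$ fraction of the marked wrinkles. Remove that group, regroup, and repeat. After spending $B\ln(1/\varepsilon)+O(N^3)$ moves, at most an $\varepsilon$ fraction remains. ∎

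### 3.3 Small Disks

The next lemma is a version of Dynnikov's argument [5]. We use the Gauss–Bonnet formula for a quadrangulated disk. If a vertex lies in $t$ tiles, give it curvature $4-t$ if it is interior and $2-t$ otherwise. The total curvature is $4$.

**Lemma 3.5.** *The boundary of a rectangular disk with $A$ tiles can be untangled in $O(AN^3)$ moves.*

**Proof.** A single rectangle has no crossings. So it suffices to remove one or two tiles from any larger disk without increasing $N$.

A *chord* is an interior edge with both ends on the boundary. Let $D$ be the part cut off by an outermost chord $e$. If there is no chord, let $D$ be the whole disk and let $e$ be any boundary edge. In either case $D$ has no chords.

Suppose a boundary vertex of $D$, not on $e$, lies in only one tile. Then that tile meets the boundary of the whole disk in a path of two or three edges, and we peel it.

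Otherwise, $D$ contains a wrinkle, by Gauss–Bonnet and because interior degrees are even. If some wrinkle is not blocked, we remove it. So suppose all wrinkles in $D$ are blocked. The two tiles of each are bounded by paths $v_1t_1v_2$ and $v_1t_2v_2$, where $t_1$ is on the side away from $e$. Choose the wrinkle for which the region beyond $v_1t_1v_2$ is minimal.

If $t_1$ were interior, this region would be a disk whose only positive curvature is at $v_1$, $t_1$, and $v_2$, contradicting Gauss–Bonnet. So $v_1t_1v_2$ lies on the boundary. The vertex $t_2$ is interior, since otherwise $D$ would consist of the two tiles and the first case would apply. We peel both tiles. ∎

## 4 Shallow Spanning Disks

### 4.1 Normal Form

An arc presentation $K$ is *framed* if its rows are labeled *birth* and *death* alternately along the knot (compare Dynnikov's up and down arcs [5]). A column is *alive* from its birth row until its death row. The *collar* of $K$ is a thin annulus along $K$. It leaves each birth toward later pages and each death toward earlier pages, and at each column it sweeps through the pages in which that column is alive.

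A *spanning disk* is an embedded disk bounded by $K$ that agrees with the collar near $K$. Its *weight* is the number of interior points at which it meets the binding. Let $w(K)$ be the minimum weight.

**Lemma 4.1.** *After at most $n$ moves, an unknot diagram with $n$ crossings is isotopic to the grid diagram of a framed presentation of size $O(n)$ that has a spanning disk.*

**Proof.** Add loops to make the writhe zero, and isotope the result to a grid diagram. Insert a small zigzag in each row that is not a local minimum or maximum of height. Label the minima as births and the maxima as deaths.

The collar's outer curve runs above each birth and below each death. We may draw it behind and just to the right of each column. The knot passes over this curve once per crossing, and once at the right end of each row. The latter crossings have one sign at births and the opposite sign at deaths. So the linking number equals the writhe, which is zero, and the collar extends to a disk. ∎

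Make the binding into a $2N$-gon, with a tiny *short side* around each column. For some $m=\Theta(N\log N)$, there is a cyclic sequence of $m$ flips of triangulations of this polygon with the following properties.

- The quadrilaterals of consecutive flips share a triangle.
- Every diagonal is eventually flipped.
- For each row, in time order, two consecutive flips take place in the quadrilateral spanned by the short sides at its ends.

To construct it, start from a triangulation whose dual tree has diameter $O(\log N)$. We can move the site of flipping to an adjacent triangle by flipping a diagonal twice. For each row, consider the strip of triangles between its two short sides. Two sweeps along the strip create the required quadrilateral; flip its diagonal twice, and then undo the sweeps. Finally, make a tour that flips every diagonal twice.

Layering one tetrahedron per flip, as in [18], gives a triangulation $\mathcal T$ of $S^3$ whose successive polygons are pages. Place each row in the two triangles between its two flips.

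Order spanning disks by weight, then by their total number of intersections with the edges of $\mathcal T$, and then lexicographically by their intersection numbers with individual edges. This order on intersection vectors is invariant under translation.

The usual normalization moves do not increase any intersection number, and they never involve a point of $K$. Indeed, a short side contains no other point of the disk. Once returning arcs are removed, neither does a diagonal crossed by a row, since a second point would start a normal arc with nowhere to end. So there is a minimal spanning disk $\Delta$ made of normal triangles and quadrilaterals. It is determined by its intersection vector.

**Lemma 4.2.** *If $K$ has a spanning disk, then $w(K)\le2^{O(m)}$.*

**Proof.** Subdivide $\mathcal T$ to triangulate the exterior of $K$ with $O(m)$ tetrahedra, keeping the binding in the 1-skeleton. A solid torus with $t$ tetrahedra has an essential normal disk with $2^{O(t)}$ pieces [11]. The boundary of this disk crosses the outer curve of the collar $2^{O(m)}$ times. Isotope one curve to the other by removing bigons. Each bigon, and the final annulus, adds at most $2N$ intersections with the binding. ∎

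### 4.2 Parallel Sheets

A *cell* is a normal point, arc, triangle, or quadrilateral of $\Delta$, together with a choice of side. The cells form two copies of $\Delta$, which we orient using the chosen sides.

Let $s(x)$ be the next cell on the chosen side of $x$, if it is normally parallel to $x$, with its side pointing in the same direction. The partial map $s$ is injective, cellular, and orientation-preserving. It has no periodic cells, and it is undefined on $K$. Its orbits, which we call *classes*, number less than some $M=O(m)$.

The next proof is an exchange argument in the style of Jaco and Tollefson [14].

**Lemma 4.3.** *If $s$ is defined on a simple cycle $c$ of normal arcs, then it is defined on the disk bounded by $c$.*

**Proof.** The strips between $c$ and $s(c)$ form an embedded annulus $A$. Otherwise, two points of $c$ would face each other. A minimal subpath between two such points would sweep out a Möbius band with boundary on $\Delta$, giving a projective plane in $S^3$.

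Let $D$ and $D'$ be the subdisks of $\Delta$ bounded by $c$ and $s(c)$. By symmetry, assume that the interior of $D'$ has an intersection vector no larger than that of the interior of $D$. In particular, $D$ does not lie inside $D'$ on the side where $A$ is attached. So replacing $D$ by $A$ and a parallel copy of $D'$ gives an embedded spanning disk $\Delta^*$.

If the outside of $c$ were parallel to the inside of $s(c)$, we could push $A$ off the points of both cycles, making $\Delta^*$ smaller than $\Delta$. So inside is parallel to inside, and $\Delta^*$ is normal. By minimality it has the same intersection vector as $\Delta$, so the two disks are normally isotopic.

The resulting isomorphism is the identity on $K$ and preserves normal types. By connectivity, it is the identity outside $D$. It therefore matches $D$ with $D'$, extending $s$ along $c$.

If two matched cells are consecutive, then so are the matched cells incident to them. Working inward from $c$, we find that the matching is $s$. ∎

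Let $\Gamma$ be the barycentric subdivision of the two copies of $\Delta$, so that its vertices are the cells. Let $\operatorname{up}(x)$ and $\operatorname{down}(x)$ count the successors and predecessors of $x$ in its class, and let $\mu(x)$ be the smaller of the two. Let $E_j$ be the subcomplex where $\operatorname{up}\ge j$.

**Corollary 4.4.**

*(a) Every component of $E_j$ is simply connected. Every vertex $x$ is joined to the boundary by a path on which $\operatorname{up}\le\operatorname{up}(x)$. The same statements hold for $\operatorname{down}$.*

*(b) There is an antisymmetric, $s$-invariant function $\omega$ on the directed edges of $\Gamma$ whose sum around any simple cycle is nonzero.*

**Proof.** Applying Lemma 4.3 $j$ times proves the first statement of (a). If the path did not exist, a cycle with larger values of $\operatorname{up}$ would surround $x$, contradicting the first statement. Reversing sides gives the statements for $\operatorname{down}$.

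For (b), choose $\omega_0$ whose sum around each cycle is the signed number of triangles enclosed. By Lemma 4.3, the function $\omega_0\circ s-\omega_0$ sums to zero around every cycle in $E_1$. So it is the coboundary of a function $\psi$ on the vertices of $E_1$. Define $\Psi$ along each class by $\Psi(sx)=\Psi(x)+\psi(x)$, and let $\omega=\omega_0-d\Psi$. ∎

### 4.3 Translations

We use the following form of Brouwer's theory.

**Franks's Lemma** [8, Proposition 1.3]. *Let $f$ be an orientation-preserving homeomorphism of the plane. Let $U_1,\dots,U_k$, with $k\ge1$, be disjoint open disks, each disjoint from its own image. If for every $i$ some positive iterate of $U_i$ meets $U_{i+1}$, with indices modulo $k$, then $f$ has a fixed point.*

**Lemma 4.5.** *There is a constant $C$ such that every vertex $x$ of $\Gamma$ with $\mu(x)>0$ is within distance $CM$ of a vertex $y$ with $\mu(y)\le0.9\,\mu(x)$.*

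**Proof.** By symmetry, assume that $h:=\mu(x)=\operatorname{up}(x)$. Suppose the lemma fails. Fill the holes of the ball of radius $CM$ around $x$ to obtain a disk $D$. By Corollary 4.4(a), we have $\mu>0.9h$ on $D$. Below, *near* means within distance $cM$ of $x$, for an absolute constant $c$ that may grow from step to step. We take $C$ much larger than all these constants.

*Step 1: A translation.* Follow a simple path from $x$ on which $\operatorname{up}\le h$. Among its first $M$ vertices, two belong to the same class. Let $\pi$ be a minimal subpath joining two such vertices. It runs from a vertex $z$ to $gz$, where $g=s^\eta$ and $0<\eta<h/10$. Apart from its last vertex, $\pi$ meets each class at most once.

Both $g$ and $g^{-1}$ are defined on $D$. The translates $g^k\pi$ form a simple path. Extend it in both directions until it reaches $\partial D$, and call the result $\Lambda$. Let $L$ be the part of $D$ to the left of $\Lambda$, and let $f$ denote distance to $\Lambda$. On near vertices, $g$ preserves both $f$ and $L$.

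*Step 2: Many tracks.* We claim that for each $a=0,\dots,M-1$ there is a near path $\pi_a$ from some vertex to its image under $g$, on which $f=a$.

Say that a path in $L$ *spans* $z$ if it joins a point of $\Lambda$ before $z$ to a point of $\Lambda$ after $z$. We first show that

(∗) a near path $\gamma$ of length at most $2M+1$ that spans $z$ comes within distance $3M+1$ of $z$.

Indeed, as long as $g^k\gamma$ starts before $z$, its endpoints interleave with those of $\gamma$. So it meets $\gamma$, and in particular it remains near. The last such translate starts within distance $M$ of $z$. This proves (∗).

The vertices at distance exactly $10M$ from $z$ contain a path that spans $z$. By (∗), this path has a subpath $\kappa$ with $f\ge M$ throughout, whose two ends are joined by shortest paths of length $M$ to opposite halves of $\Lambda$.

The union of $\kappa$ and these two shortest paths spans more than one period of $\Lambda$, so it meets its image under $g$. They cannot meet where $f<M$, since that would give either a fixed vertex or a path violating (∗). So $\kappa$ contains both $y$ and $gy$ for some $y$.

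Let $\tau$ consist of the last $M$ edges of a shortest path from $y$ to $\Lambda$. The paths $\tau$ and $g\tau$ are disjoint, because $f$ takes each value once on $\tau$. Their lower ends are joined by one period of $\Lambda$, and their upper ends by a near path with $f\ge M$. These four paths bound a triangulated disk in $L$. For $0<a<M$, the set $f=a$ separates the bottom of this disk from its top. So it contains a path $\pi_a$ from $\tau$ to $g\tau$, and the claim follows.

*Step 3: No smaller translation.* We claim that $y$ and $s^iy$ cannot both be near if $0<i<\eta$.

Otherwise $s^i\pi$ is near. It is disjoint from $\Lambda$, because each class occurs only once per period. Let $y'$ minimize $f$ on $s^i\pi$, and let $\sigma$ be a shortest path from $y'$ to $\Lambda$. Then $\sigma$, one period of $\Lambda$, $g\sigma$, and one period of $s^i\Lambda$ form a simple cycle. By invariance, opposite sides of this cycle make canceling contributions to the sum of $\omega$. This contradicts Corollary 4.4(b).

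*Step 4: A periodic chain.* Call a vertex $y$ *steady* if it is joined to $gy$ by a path that stays within distance $100M$ of $y$ and satisfies $\operatorname{up}\ge\operatorname{up}(y)-\eta$. If $y$ is near and steady, then $g^{\pm1}y$ are steady. The vertex $z_a$ of $\pi_a$ that minimizes $\operatorname{up}$ is steady. Two of these $M$ vertices, say $z_a$ and $z_b$, belong to the same class.

Let $\sigma$ be a shortest path from $z_a$ to a steady vertex of this class with $f=b$. This path is disjoint from $g\sigma$, since otherwise we could shorten it by translating its tail by $g^{\pm1}$. By Step 3, the paths $\sigma_i=s^i\sigma$ for $0\le i<\eta$ are pairwise disjoint. Each is also disjoint from its image under $g$.

The ends of $\sigma$ are steady vertices $y$ and $s^\delta y$, with $\delta>\eta$. Given $i$, choose $0\le i'<\eta$ with $i'\equiv i-\delta\pmod\eta$. Then a positive power of $g$ sends $s^iy\in\sigma_i$ to $s^{i'}s^\delta y\in\sigma_{i'}$.

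Because $y$ is steady, this orbit segment lies on a path with
$$\operatorname{up}\ge\operatorname{up}(s^\delta y)-\eta>2\eta.$$
Iterating $i\mapsto i'$ from $0$ gives a cyclic chain of paths $\sigma_i$. These paths and the connecting orbit segments lie in a connected graph $G\subseteq E_{2\eta}$.

The set $G\cup gG$ lies in one component $U$ of $E_\eta$, which is simply connected. Identify the open disk containing $U$ with the plane. Extend $g|_U$ to an orientation-preserving homeomorphism of this plane. It has no fixed point in $U$.

Remove all fixed points, and take the universal cover of the remaining component that contains $U$. This cover is again a plane, and $U$ lifts to it homeomorphically. Since $G$ is connected, some lift of the homeomorphism agrees with $g$ on the lifted copy of $G$. That lift has no fixed points, so thin neighborhoods of the paths in our chain contradict Franks's Lemma. ∎

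### 4.4 Back to Rectangles

**Lemma 4.6.** *Let $W=w(K)$. Then $K$ bounds a rectangular disk with $O(m(W+N))$ tiles, of which $O(Nm)$ touch knot levels. Each knot row has a single rectangle. The disk has a connected subgraph, its core, that contains the boundary and has $O(m+W/m^9)$ edges. Every vertex is within distance $\rho=O(m\log m)$ of the core.*

**Proof.** The disk $\Delta$ meets each page of $\mathcal T$ in disjoint *chords* between binding points. From one page to the next, the chords change by a nested family of saddles, one for each normal quadrilateral that separates the old diagonal from the new one.

Let a point move through the pages, passing through every saddle and every row. It needs to cross each chord only $O(1)$ times per flip, because the saddles of a nested family can be visited consecutively. At each time, record for each chord the binding interval on the side away from the moving point. These intervals are nested or disjoint, and only outermost intervals change. So they sweep out a rectangular disk with the stated numbers of tiles.

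Next we map normal points of $\Delta$ to vertical levels. A point on the binding maps to itself. For a point on a diagonal $e$, note that all flips between the creation and destruction of $e$ lie on the same side of $e$, because consecutive flips share a triangle. Follow the chord through the point to the other side of $e$. Its endpoint there is the same in every page containing $e$, and we map the point to that level.

The two ends of a normal arc lie on one chord, so their images are at distance at most $2$. Thus the map increases distances in $\Gamma$ by at most a constant factor. Every vertical level is in its image, and every horizontal level is adjacent to a vertical one.

Let $j=\lfloor W/m^{10}\rfloor$. There are $O(M(j+1))$ cells with $\mu\le j$. By Corollary 4.4(a), together with the boundary they form a connected set. Their images, joined by short paths, form the core. Since $\mu\le W+N$ everywhere, $O(\log m)$ applications of Lemma 4.5 lead from any cell to this set. ∎

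Conversely, take a rectangular disk in which each knot row has a single rectangle. Its horizontal slices give disjoint chords in the pages, and these sweep out a spanning disk for the boundary knot. The weight of this disk is at most twice the number of tiles.

## 5 Upper Bound

**Lemma 5.1.** *Let $K$ be a framed presentation of size $N$ with $m^{10}\le W=w(K)<\infty$. Then $O(N^4\log^5N)$ Reidemeister moves transform $K$ into a framed presentation $K'$ of the same size with $w(K')\le W/m$.*

**Proof.** Take the rectangular disk of Lemma 4.6. Choose a spanning tree of the core that contains all boundary edges but one, and extend it by breadth-first search to a spanning tree $F$. Every path in $F$ has at most $2\rho$ edges outside the core. Partition the tiles into $O(W/m^5)$ pieces, each with at most $m^6$ tiles.

Set aside every piece that touches a knot level or has more than $\rho$ core edges. Since we may take $\rho\ge m$, these pieces contain
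$$O(m^8+W/m^4)=O(W/m^2)$$
tiles in total.

Apply Lemma 2.2 to all other pieces simultaneously, with $\lambda=3\rho$. This takes $O(\rho\log m)=O(N\log^3N)$ rounds. Carry out each round by Lemma 3.4 with $\varepsilon=m^{-12}$, at a cost of $O(N^3\log^2N)$ moves. If a scheduled wrinkle is missed, abandon its piece.

Each round abandons $O(W/m^{11})$ pieces, so the abandoned pieces contain $O(W/m^2)$ tiles in total. Every other piece ends with $O(\rho^2)$ tiles, for a total of $O(W\log^2m/m^3)$. No tile at a knot level is removed. So the final disk gives a spanning disk of weight $O(W/m^2)$, which is at most $W/m$. ∎

**Proof of Theorem 1.1.** Apply Lemma 4.1 to obtain a framed presentation of size $N=O(n)$. By Lemma 4.2, after $O(m/\log m)=O(N)$ applications of Lemma 5.1 the weight is less than $m^{10}$. These applications use $O(N^5\log^5N)$ moves.

Now the disk of Lemma 4.6 has $O(m^{11})$ tiles, and its core has $O(m)$ edges. Add a border using Lemma 3.2. Apply Lemma 2.2 to the whole of the original disk, as a single piece with $\lambda=O(\rho)$. With $\varepsilon=m^{-12}$, Lemma 3.4 now misses no wrinkles. After $O(N^4\log^5N)$ moves, only $O(\rho^2)=O(N^2\log^4N)$ tiles remain. Lemma 3.5 finishes the job in $O(N^5\log^4N)$ further moves.

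Every diagram along the way is a grid diagram of size $O(N)$, a polar diagram, a view of a polygon with $O(N)$ edges, or an intermediate stage of one of the sweeps above. Each has $O(N^2)$ crossings. ∎

Our bound is still far from the quadratic lower bound of Hass and Nowik. One factor of $n$ comes from repeating Lemma 5.1 about $n$ times. This happens because Lemma 4.5 may use the same classes again at every scale of $\mu$. Can the separators at all scales be chosen with nearly linear total length? A positive answer would be a natural route to a bound of $n^{4+o(1)}$.
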